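\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem*{mainteo}{Main Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

\title[Two minimal sets over an ergodic translation]{Smooth diffeomorphisms on $\T^2$ semiconjugated to an ergodic translation and having two minimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ diffeomorphisms of $\T^2$ which are semiconjugated to an ergodic translation of $\T^2$, of badly approximable type, and have two different minimal sets. In particular no fiber of the semiconjugacy is a point. They are holonomy maps of a foliation obtained by iterating a derived from Anosov diffeomorphism of $\T^3$ with two trapping regions. We also give a minimal, real analytic example in which the semiconjugacy is open and all its fibers are pseudo-arcs.
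\end{abstract}
\maketitle

\section{Introduction.}

For a circle homeomorphism semiconjugated to an ergodic rotation, Poincar\'e's theory says that there is only one minimal set and that all but countably many fibers of the semiconjugacy are points. Denjoy's theorem (\cite{D}) adds that in class $C^2$ every fiber is a point. How much of this survives on the torus? Say that $f:\T^2\to\T^2$ is \emph{semiconjugated} to a translation $R$ of $\T^2$ if $h\circ f=R\circ h$ for a continuous map $h$ homotopic to the identity.

The analogue of Denjoy's theorem, asked for in \cite{NS}, is false. After the topological examples of Rees (\cite{R1}, \cite{R2}), McSwiggen (\cite{McS}) found $C^{3-\ep}$ examples with wandering domains. Passeggi and Sambarino (\cite{PS}) found minimal $C^{3-\ep}$ examples whose fibers are points or arcs. These two constructions have cubic rotation vectors. For Liouville vectors there are $C^\infty$ and analytic examples (\cite{WZ}, \cite{WY}).

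The examples of \cite{McS} and \cite{PS} still agree with Poincar\'e's picture. Many fibers are points, and a single such fiber forces the minimal set to be unique, since every minimal set meets every fiber. Kwakkel (\cite[Question 1]{Kw}, see also \cite{Po}) asked whether uniqueness holds for all totally irrational pseudo-rotations. It holds for skew products over a rotation (\cite{BCJL}). In general it fails, by an example of Avila which is presented, and made area preserving, in \cite{L}. That example is a homeomorphism with uncountably many minimal sets and a \emph{circle} rotation as a factor. Its vertical displacement counts the visits of a rotation to an interval, so its deviations are unbounded by Kesten's theorem (\cite{Ke}), and it is not semiconjugated to a translation of $\T^2$. For maps semiconjugated to an ergodic translation of $\T^2$ we know of no earlier example with two minimal sets, even among homeomorphisms.

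We show that Poincar\'e's picture fails for such maps, and that smoothness together with the strongest Diophantine condition does not restore it. Let $\beta$ be the real root of $t^3=t^2+t+1$.

\begin{mainteo}
Let $R$ be an ergodic translation of $\T^2$ by a vector with coordinates in $\Q(\beta)$. There exists a diffeomorphism $f:\T^2\to\T^2$ of class $C^\infty$ such that:
\begin{itemize}
\item $f$ is isotopic and semiconjugated to $R$.
\item $f$ has two disjoint minimal sets. In particular it is not uniquely ergodic.
\item Every fiber of the semiconjugacy meets both sets. Hence the diameters of the fibers are bounded away from zero.
\item $f$ has zero entropy.
\end{itemize}
\end{mainteo}

These vectors are dense, and they are badly approximable, since their coordinates together with $1$ form a basis of a cubic field.

The shape of the fibers when $f$ is minimal is a question raised in \cite{PS}. They are always connected (\cite{HJ}). It turns out that here too they can all be nontrivial.

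\begin{teo}\label{pseudo}
There exists a minimal, area preserving, real analytic diffeomorphism of $\T^2$ which is semiconjugated to an ergodic translation by an open map all of whose fibers are pseudo-arcs.
\end{teo}

The idea of using the holonomy of a foliation associated to a derived from Anosov diffeomorphism of $\T^3$ comes from \cite{McS} and \cite{PS}. There are two new points. The first is a diffeomorphism $g$ which traps both spines of the genus three Heegaard splitting of $\T^3$. The second replaces the $C^r$ Section Theorem, which is responsible for the bound $r<3$ in those papers. We iterate a linear foliation by $g$, changing coordinates at each step. The coordinates chosen at step $n$ contain very strong contractions. Thanks to them, steps $2n$ and $2n+1$, including the creation of their own contractions, cost only a $C^\infty$ small perturbation. Making a diffeomorphism small by a conjugation is a device familiar from the study of distortion elements (\cite{CF}, \cite{A}). No partial hyperbolicity is used.

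Section \ref{secda} contains the construction of $g$. In Section \ref{sechol} we deduce the Main Theorem from the smooth convergence of the foliations, which is proved in Section \ref{secsmooth}. Theorem \ref{pseudo} is proved in Section \ref{secmin}, independently of the rest.

\section{A derived from Anosov diffeomorphism with two trapping regions.}\label{secda}

Smooth means $C^\infty$. We use the maximum norm, and $\cN_\delta(\cdot)$ is the closed $\delta$-neighborhood. Objects on $\T^3$ and their lifts to $\R^3$ have the same name. Consider
$$A(x_1,x_2,x_3)=(x_1+x_2+x_3,\,x_1,\,x_2).$$
It has the eigenvector $\omega=(\beta^2,\beta,1)$, with eigenvalue $\beta$, and two complex eigenvalues of modulus $\beta^{-1/2}$. Let $\pi$ be the projection along $\omega$ onto the stable plane, so that $\|\pi A^k\|\le C\beta^{-k/2}$. Let $\cL$ be the oriented foliation of $\T^3$ by lines of direction $\omega$. A vector is \emph{positive} if its three components are positive.

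The points of $(\frac12\Z)^3$ are called \emph{vertices}. The \emph{walls} $\cW_k=\{x_k\in\frac14+\frac12\Z\}$, $k=1,2,3$, whose union we call $\cW$, cut the space into the \emph{cells} $C_v=\{|x-v|<\frac14\}$, one for each vertex $v$. For $i=0,1$ set
$$\tau^i=\{x:\text{ at least two coordinates of $x$ are equal to } i/2 \text{ mod } 1\}.$$
In $\T^3$ these are two disjoint bouquets of three circles. Each contains four of the eight vertices, which we say have \emph{color} $i$.

Set $Q=[-1,1]^2$, $r=2^{-10}$ and $J=[\frac13,\frac23]$. Fix disjoint compact intervals $I_1<I_2<\dots<I_{21}$ in $\inte J$, and let $\alpha_a:I_a\to J$ be the increasing affine bijections. A \emph{flow box} is a set $\{p+s\omega: p\in\Delta,\ s_0(p)\le s\le s_1(p)\}$, where $\Delta$ is a smoothly embedded square in the stable plane and $s_0<s_1$ are smooth. It comes with a positively oriented chart $(p,t)\in Q\times[0,1]$ in which $\partial_t$ is a positive multiple of $\omega$. The goal of this section is the following.

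\begin{prop}\label{model}
There are a smooth diffeomorphism $g$ of $\T^3$ homotopic to a power $A^m$, disjoint compact sets $U^0,U^1$, flow boxes $B_v\subset C_v$, and a negative power $\rho$ of $2$, such that:
\begin{enumerate}
\item $g(U^i)\subset U^i$, and $B_v\subset U^i$ if $v$ has color $i$.
\item $g\cL=\cL$ outside the boxes. In $B_v$ the leaves of $g\cL$ are the curves $t\mapsto(\Gamma^v_t(p),t)$, where $\Gamma^v_t$ is an isotopy supported in $\inte(rQ)$, starting at the identity, and stationary near $0$, near $1$ and on $J$.
\item For all $v$ and $a$, the set $Q\times I_a\subset B_v$ is sent into one of the boxes by
$$g(p,t)=(\rho p+(c,c),\,\alpha_a(t)),$$
where $c=c(v,a)$ and $\rho Q+(c,c)\subset r^2Q$.
\end{enumerate}
\end{prop}

\subsection{Straightening a vector field near the walls.}

In the next lemma it is essential that $\zeta$ does not depend on the vector field.

\begin{lema}\label{walls}
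There is $C_0$ such that the following holds for all small $\zeta>0$. For every smooth positive vector field $Y$ on $\T^3$ there is a diffeomorphism $\Xi$, with $|\Xi-\id|\le C_0\zeta$, such that $\Xi_*Y$ is a positive multiple of $\omega$ on $\cN_\zeta(\cW)$.
\end{lema}

\begin{proof}
We first make $Y=\omega$ on some neighborhood of $\cW$. We use diffeomorphisms which are arbitrarily $C^0$ close to the identity and preserve each $\cW_k$, so that $Y_k$ remains positive on $\cW_k$.

Fix $i$ and $k$. Near $\cW_k$ solve $Yw=\omega_i-Y_i$ with $w=0$ on $\cW_k$. Consider
$$x\mapsto x+\chi(s)w(x)e_i,$$
where $s$ is the signed distance to $\cW_k$, and $0\le\chi\le1$ is equal to $1$ near $0$, has small support, and has $\sup|s\chi'(s)|$ small. On $\cW_k$ the number $1+\partial_iw$ equals $1$ if $k\ne i$ and $\omega_i/Y_i$ if $k=i$. Also $w=O(s)$. So $1+\partial_i(\chi w)>0$ and the map is a diffeomorphism. It makes the $i$-th component of the field equal to $\omega_i$ near $\cW_k$, and carries the other two components along unchanged.

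For each $i$ do this first with $k=i$, and then with the other two values of $k$. If $Y_i=\omega_i$ already holds near $\cW_{k'}$, then $w=0$ near $\cW_k\cap \cW_{k'}$, and the map is the identity near $\cW_{k'}$ when the support of $\chi$ is small. After nine steps $Y=\omega$ near $\cW$.

It remains to enlarge the neighborhood. Take a smooth $\mu\ge0$, equal to $0$ on $\cN_\zeta(\cW)$ and to $1/\zeta$ outside $\cN_{2\zeta}(\cW)$, and set
$$u(x)=\int_0^\infty\exp\Big(-\int_0^t\mu(x-s\omega)\,ds\Big)dt.$$
During a time $t$, a line of $\cL$ spends at most $24\zeta(t+1)$ in $\cN_{2\zeta}(\cW)$. So for $\zeta\le1/48$ the integrand is at most $\min(1,e^{24-t/2\zeta})$. Hence $u$ is smooth and $0<u\le50\zeta$. Moreover $\partial_\omega u=1-\mu u$, which is $1$ on $\cN_\zeta(\cW)$.

Take a smooth $\frac12$-periodic function $\vartheta$ with $|\vartheta|\le600\zeta$ and $\vartheta(\frac14+s)=s$ for $|s|\le300\zeta$. Define a vector field $Z=O(\zeta)$ by
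$$Z_k=-\omega_ku-\vartheta(x_k-\omega_ku).$$
Where the signed distance $s$ to $\cW_k$ satisfies $|s|\le\zeta$ we have $Z_k=-s$. On $\cN_\zeta(\cW)$ we have $\partial_\omega Z=-\omega$. Therefore the time $\log2$ map $E_\zeta$ of $Z$ sends $\cN_\zeta(\cW)$ into $\cN_{\zeta/2}(\cW)$, and there its derivative sends $\omega$ to $\omega/2$. The composition $E=E_{\zeta/2^n}\circ\dots\circ E_{\zeta/2}\circ E_\zeta$ moves points by $O(\zeta)$, uniformly in $n$. For large $n$, take as $\Xi$ the map of the first part followed by $E^{-1}$.
\end{proof}

\subsection{A nonlinear version of $A$.}

For small $\ep>0$ take a smooth nondecreasing function $\varphi$ such that
$$\varphi(t+1)=\varphi(t)+1,\qquad \varphi=\tfrac12\text{ on }[-\ep,\ep],\qquad \varphi=1\text{ on }[2\ep,1-2\ep].$$
Define
$$S(x)=(x_3+\varphi(x_1+x_2),\,x_1,\,x_2).$$
This diffeomorphism is homotopic to $A$, and its derivative sends positive vectors to positive vectors. It acts on the circles of each $\tau^i$ essentially as the tribonacci substitution of \cite{Ra}. By a \emph{staircase} we mean a bi-infinite edge path in the lifted graph $\tau^i\subset\R^3$ along which all coordinates are nondecreasing.

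\begin{lema}\label{stairs}
For every staircase $P\subset\tau^i$ there is a staircase $P'\subset\tau^i$, containing the images of the vertices on $P$, such that $S(\cN_\delta(P))\subset\cN_{5\delta}(P')$ whenever $\ep\le\delta\le\frac1{100}$.
\end{lema}

\begin{proof}
Let $S_0$ be the multivalued map obtained by replacing $\varphi(t)$ with $\lceil t\rceil$ for $t\notin\Z$ and with $[t,t+1]$ for $t\in\Z$. A point $y\in\tau^i$ has $y_1+y_2\in\Z$ exactly when it lies on a line of $\tau^i$ parallel to $e_3$. So $S_0$ sends the open edges of $P$ of directions $e_1$ and $e_2$ to edges of $\tau^i$ of directions $e_2$ and $e_3$. It sends the pieces of $P$ between them to the segments of direction $e_1$ which join these images. Thus $P'=S_0(P)$ is a staircase, and $S(v)\in S_0(v)$ for each vertex $v$.

Let $|x-y|\le\delta$ with $y\in P$. If $y_1+y_2$ is at distance more than $4\delta$ from $\Z$, then $\varphi(x_1+x_2)=\lceil y_1+y_2\rceil$ and $|S(x)-S_0(y)|\le\delta$. Otherwise $y$ is within $4\delta$ of a point $w\in P$ with $w_1+w_2=n\in\Z$. Then $\varphi(x_1+x_2)\in[n,n+1]$, so $S(x)$ is within $5\delta$ of the set $S_0(w)$.
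\end{proof}

The next lemma says that, after applying $S^m$, all increasing curves leaving a vertex begin by following one and the same long path. Write $\Sigma x=x_1+x_2+x_3$.

\begin{lema}\label{tails}
There is $m$ such that the following holds for all small $\ep$. For each vertex $v$, of color $i$, there are a staircase $P_v\subset\tau^i$ through $S^m(v)$ and a function $\lambda_v$, equal to a coordinate of an iterate of $S$ plus a constant, such that the set
$$D_v=\{x:\ x_k\ge v_k-\ep/2\text{ for }k=1,2,3,\ \ \lambda_v(x)\le\tfrac15\}$$
satisfies:
\begin{enumerate}
\item If $|x-v|\le\ep/2$, then $\lambda_v(x)<\frac15$ and $|S^m(x)-S^m(v)|\le\ep/2$.
\item $D_v\subset C_v$ and $S^m(D_v)\subset\cN_{1/100}(P_v)$.
\item If $x\in D_v$ and $\lambda_v(x)=\frac15$, then $\Sigma(S^m(x)-S^m(v))\ge12$.
\end{enumerate}
\end{lema}

\begin{proof}
On $\T^3$ the map $S$ permutes the vertices of color $0$ cyclically,
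$$(0,0,\tfrac12)\mapsto(0,0,0)\mapsto(\tfrac12,0,0)\mapsto(0,\tfrac12,0)\mapsto(0,0,\tfrac12),$$
and it commutes with the translation by $(\frac12,\frac12,\frac12)$. Call $k$ \emph{active} if the first two coordinates of $S^k(v)$ have integer sum. Active times come in consecutive pairs, with period four.

Take $x$ such that all coordinates of $x-v$ are at least $-\ep/2$, and put $d^k=S^k(x)-S^k(v)$. Since $\varphi$ is constant on the $\ep$-neighborhood of each point of $\frac12\Z$, induction gives
$$d^{k+1}=(d_3^k+\Delta_k,\,d_1^k,\,d_2^k),\qquad\Delta_k\ge0.$$
Here $\Delta_k=0$ if $|d^k|\le\ep/2$, while $\Delta_k\ge\frac12$ if $k$ is active and $d_1^k+d_2^k\ge2\ep$. Let $k_0\le2$ be the first active time and set $\lambda_v(x)=d_1^{k_0+1}$. Item (1) is clear.

If $x\in D_v$ then $\Delta_{k_0}<\frac12$, so the last two coordinates of $d^{k_0+1}$ have modulus at most $3\ep$. Each coordinate of $d^0$ is at most some coordinate of $d^{k_0+1}$, hence at most $\frac15$. This gives $D_v\subset C_v$. Moreover $S^{k_0+1}(x)$ is within $3\ep$ of the line $S^{k_0+1}(v)+\R e_1$, which is a staircase in $\tau^i$. Lemma \ref{stairs} now gives (2), provided that $3\cdot5^m\ep\le\frac1{100}$.

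Finally let $\lambda_v(x)=\frac15$. From time $k_0+1$ on, $d^k$ has a coordinate which is at least $\frac15$ and moves cyclically through the three positions. At one of any two consecutive times it is in the first or the second position. So the nondecreasing quantity $\Sigma d^k$ gains at least $\frac12$ at each pair of active times. This proves (3) for a large $m$ independent of $\ep$.
\end{proof}

\subsection{Proof of Proposition \ref{model}.}

Fix $\zeta\le\frac1{100}$ as in Lemma \ref{walls}, with $C_0\zeta\le\frac1{50}$. Fix $m$ and $\ep$ as in Lemma \ref{tails}. Let $\kappa$ be an increasing diffeomorphism of $\R$ which commutes with the translation by $\frac12$, fixes $0$ and $\frac14$, and sends $\{|s|\le\frac14-\frac\zeta2\}$ into $\{|s|\le\frac\ep2\}$. Set $K=\kappa\times\kappa\times\kappa$. The field $(S^mK)_*\omega$ is positive. Let $\Xi$ be given for it by Lemma \ref{walls}, and put
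$$g_0=\Xi\circ S^m\circ K.$$
Then $g_0\cL=\cL$ outside the cubes $C'_v=\{|x-v|\le\frac14-\zeta\}$.

\emph{The boxes and the trapping regions.} Choose a flow box which contains $C_v'$ in its interior and lies in $\{|x-v|<\frac14-\frac\zeta2\}$. For instance, take a smooth strictly convex body between the two cubes, and keep the part over a suitable embedded square. Prolong each segment of this box forward until $\lambda_v\circ K=\frac15$. Since $\lambda_v\circ K$ has positive derivative and is unbounded along $\cL$, we obtain a flow box $B_v$ with $K(B_v)\subset D_v$. As $K$ preserves the cells, $B_v\subset C_v$. Choose its chart so that $C_v'\subset\inte(rQ)\times(0,1)$.

Let $U^i$ be the union of $\cN_{1/10}(\tau^i)$ and the four boxes of color $i$. The set $\cN_{1/10}(\tau^i)$ meets no closed cell of the other color, so $U^0\cap U^1=\emptyset$. We have $K(\cN_{1/10}(\tau^i))\subset\cN_\ep(\tau^i)$, and $\tau^i$ is a union of staircases. So Lemmas \ref{stairs} and \ref{tails} give
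\begin{equation}\label{trap}
g_0(U^i)\subset\cN_{3/100}(\tau^i)\subset\inte U^i.
\end{equation}

\emph{Crossings.} The lifted leaves of $g_0\cL$ leave every compact set in both directions, and $g_0\cL=\cL$ near the boundary of each box. So inside $B_w$ they run from the bottom to the top, with a holonomy supported in $\inte(rQ)$. They cross the walls only in the positive direction, and hence never return to a cell.

Let $w_0=S^m(v),w_1,\dots,w_{22}$ be consecutive vertices on $P_v$, and let $\gamma$ be a vertical segment of $B_v$. By Lemma \ref{tails}, the arc $g_0(\gamma)$ starts in $C_{w_0}$, stays in $\cN_{3/100}(P_v)$, and ends with $\Sigma>\Sigma w_{22}=\Sigma w_0+11$. A point of this arc with $\Sigma=\Sigma w_a$ is within $\frac{12}{100}$ of $w_a$, so it lies in $C'_{w_a}$. Thus $g_0(\gamma)$ crosses $B_{w_1},\dots,B_{w_{21}}$ completely and in this order. The entrance points define orientation preserving embeddings $e_{v,a}:Q\to\inte(rQ)$. Those which correspond to the same box of $\T^3$ have disjoint images, because $g_0$ is injective.

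\emph{Normalization.} We use two classical facts. Two families of the same finite number of disjoint, orientation preserving embeddings of $Q$ in an open square differ by a compactly supported diffeomorphism (\cite{Pa}). Every compactly supported diffeomorphism of an open square is isotopic to the identity with compact support (\cite{Sm}).

Fix $\rho$ small. For each box $B_w$ we can then choose an isotopy $\Gamma^w_t$ as in (2) with two properties. First, $\Gamma^w_1$ is the holonomy of $g_0\cL$ in $B_w$. Second, for all the embeddings $e_{v,a}$ into this box, the maps $\Gamma^w_{1/2}\circ e_{v,a}$ are homotheties $p\mapsto\rho p+(c,c)$ onto disjoint squares in $r^2Q$. The foliation defined by $\Gamma^w_t$ has the same holonomy as $g_0\cL$, and agrees with it near $\partial B_w$. Matching the leaves with the same entrance point, we see that the two differ by a diffeomorphism supported in $\inte B_w$. Compose $g_0$ on the left with these diffeomorphisms.

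Now the image of $\{p\}\times[0,1]\subset B_v$ contains the segments $\{\rho p+(c,c)\}\times J$ of $B_{w_1},\dots,B_{w_{21}}$, in this order. To obtain (3), compose on the right with a reparametrization of the leaves of $\cL$ which preserves each $B_v$ and is supported in slightly wider boxes. This does not change the image of $\cL$, so (2) holds. Item (1) follows from \eqref{trap}. \qed

\section{The holonomy map on $\T^2$.}\label{sechol}

Given diffeomorphisms $\Psi_1,\Psi_2,\dots$ supported in the interior of the boxes, define
$$\Phi_1=g,\qquad\Phi_{j+1}=\Phi_j\circ\Psi_j\circ g.$$
Notice that $\Phi_j(U^i)\subset U^i$, whatever the $\Psi_j$ are. In Section \ref{secsmooth} we use this freedom to prove the following.

\begin{prop}\label{smooth}
One can choose the $\Psi_j$, and smooth nonvanishing vector fields $X_j$ positively tangent to $\Phi_j\cL$, so that:
\begin{enumerate}
\item $X_j=X_1$ outside the subsets $rQ\times J$ of the boxes, and on these subsets the $t$-component of $X_j$ is $1$.
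\item The image under $\Phi_j$ of any vertical segment of a box is an orbit segment of $X_j$ of duration at least $2^j/3$.
\item $X_j$ converges in the $C^\infty$ topology to a vector field $X$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of the Main Theorem]
By (1), $X$ does not vanish. By (2), each $U^i$ contains orbit segments of $X_j$ whose duration tends to infinity. A limit of their midpoints has its whole $X$-orbit in $U^i$. So the flow of $X$ has two disjoint nonempty compact invariant sets $\Lambda^i\subset U^i$.

We construct the semiconjugacy in the manner of Franks (\cite{F}). On $\R^3$ set $h_j=\pi A^{mj}\Phi_j^{-1}$. This map is constant along the orbits of $X_j$, since $A$ preserves $\cL$. It satisfies $h_j(x+n)=h_j(x)+\pi n$ for $n\in\Z^3$. Moreover
$$h_{j+1}-h_j=\pi A^{mj}\circ(A^mg^{-1}\Psi_j^{-1}-\id)\circ\Phi_j^{-1}.$$
The middle factor is bounded independently of $j$, because $\Psi_j$ preserves each cell. So $h_j$ converges uniformly to a continuous map $h_\infty$, with the same equivariance, which is constant along the orbits of $X$. As $h_\infty-\pi$ is bounded, each orbit stays at a uniformly bounded distance from a line of $\cL$.

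Next we find a cross section. The orbits of $X$ follow $\cL$ outside the boxes, and by (1) they cross the boxes from bottom to top. Hence they leave each cell in bounded time, crossing a wall positively. So the increment of $\Sigma x$ along orbits tends to infinity uniformly. By the previous paragraph the same is true for $x_3$. Following Schwartzman (\cite{Sc}), take $T$ large and average along the flow $X^t$:
$$\theta=\frac1T\int_0^Tx_3\circ X^t\,dt.$$
Then $X\theta>0$ and $\theta(x+n)=\theta(x)+n_3$. So $\theta$ induces a smooth fibration of $\T^3$ over the circle, homotopic to $x_3$. Its fiber $M$ over $0$ is a closed connected surface with fundamental group $\Z^2\times\{0\}$, hence a torus. Let $f:M\to M$ be the first return map, a smooth diffeomorphism.

Let $H(x)$ be the point of the line $h_\infty(x)+\R\omega$ whose third coordinate is $\theta(x)$. Then $H(x+n)=H(x)+n$, so $H$ induces a map $h:M\to\T^2\times\{0\}$ which is an isomorphism on fundamental groups. Along an orbit, $H$ increases by $\omega$ when $\theta$ increases by $1$. Therefore
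$$h\circ f=h+(\beta^2,\beta).$$
Identify $M$ with $\T^2$ by a diffeomorphism homotopic to $h$. Then $h$ is homotopic to the identity. So $f$ is homotopic, and hence isotopic, to the identity.

The disjoint compact invariant sets $\Lambda^0\cap M$ and $\Lambda^1\cap M$ contain two minimal sets. The image of each under $h$ is compact and invariant under a minimal translation, so it is $\T^2$. Thus every fiber meets both. Finally, a smooth surface diffeomorphism with positive entropy has periodic points (\cite{Ka}), and $f$ has none.

This settles the vector $(\beta^2,\beta)$. If $(a_1,a_2)\in\Q(\beta)^2$ gives an ergodic translation, then $a_1,a_2,1$ is a basis of $\Q(\beta)$ over $\Q$. So there is a nonsingular integer matrix $L$ sending $(a_1,a_2,1)$ to a positive multiple of $\omega$. Lift $X$ and the $\Lambda^i$ by the covering $L:\T^3\to\T^3$, and repeat the construction of $\theta$ and $H$ in the coordinates of the cover.
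\end{proof}

\section{On the smoothness of the limit foliation.}\label{secsmooth}

To pass from $\Phi_j\cL$ to $\Phi_{j+1}\cL$ we must insert prescribed holonomies in the long tubes $\Phi_j(B_v)$. We write each holonomy as a product of shears and a very small remainder. Each shear is then inserted at a place where the tube is strongly contracted in the direction of the shear.

\subsection{Approximation by products of shears.}

Let $\xi_0,\xi_1$ be smooth functions supported in $(-\frac14,\frac14)$ such that
\begin{equation}\label{xi}
\xi_e(s)=(1+s)^e\quad\text{for }|s|\le\tfrac18,\quad e=0,1.
\end{equation}
Let $\psi$ be smooth, supported in $(-10r,10r)$, with $|\psi|\le10r$. A \emph{move} with \emph{profile} $\psi$ is the time one map of one of the vector fields
$$\psi(x)\,\xi_e(y-x)\,\partial_y,\qquad\psi(y)\,\xi_e(x-y)\,\partial_x\qquad(e=0,1).$$
So there are four \emph{types} of moves. They are supported in $\inte Q$, and the inverse of a move is a move.

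Let $V$ and $H$ be a vertical and a horizontal move with $e=0$ and profiles $\psi$ and $\chi$. Consider the plane shears $V_0(x,y)=(x,y+\psi(x))$ and $H_0(x,y)=(x+\chi(y),y)$. We have $V=V_0$ on the support of $H$, and $H=H_0$ on the support of $V_0$. Hence
$$VHV^{-1}H^{-1}=V_0HV_0^{-1}H^{-1}=V_0H_0V_0^{-1}H_0^{-1}=:[\psi,\chi].$$
For small profiles, $[\psi,\chi]$ is supported near $\operatorname{supp}\psi\times\operatorname{supp}\chi$.

Put $O=(-2r,2r)^2$ and $T_0=\id$. Let $T_1$ and $T_2$ be the vertical and the horizontal move with $e=1$ and a fixed profile equal to the identity function on $[-2r,2r]$. On $O$ we have
$$T_1(x,y)=(x,\ x-1+(1+y-x)e^x).$$
So $T_1$ has Jacobian $e^x$ on $O$, and $T_2$ has Jacobian $e^y$. Both send $O$ into $5rQ$.

A \emph{block} is a map $T_i^{-1}[\psi,\chi]T_i$, where $[\psi,\chi]$ is supported in $T_i(O)$. It is a product of at most six moves, and \emph{it does not depend on the choice of $\xi_0,\xi_1$} satisfying \eqref{xi}. The next lemma is a high order version of the Lie--Trotter product formula.

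\begin{lema}\label{approx}
Let $D$ be a diffeomorphism supported in $\inte(rQ)$ and let $k\ge1$. For every large $\ell$ there is a product $W$ of at most $\ell$ blocks such that
$$\|DW^{-1}-\id\|_{C^k}\le\ell^{-k^2}.$$
The $C^k$ norms of the profiles are bounded independently of $\ell$.
\end{lema}

\begin{proof}
We consider families indexed by $\delta\to0$, and write $\mathcal O(\delta^a)$ for a family each of whose $C^s$ norms is at most $C_s\delta^a$. We use a standard consequence of the chain rule and Gronwall's inequality. If $\sum_n\|u_n\|_{C^s}\le C_s\delta^a$ for all $s$, with $a>0$, then the composition of the maps $\id+u_n$ is
\begin{equation}\label{product}
\id+\sum_n u_n+\mathcal O(\delta^{2a}),
\end{equation}
whatever the number of factors.

\emph{Claim.} Let $E=\id+\mathcal O(\delta^a)$, with $a\ge1$, be supported in a fixed compact subset of $O$. Then $E=W+\mathcal O(\delta^{3a/2})$, where $W$ is a product of at most $1/\delta$ blocks supported in a fixed compact subset of $O$.

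Write $E-\id=v=(v',v'')$ and $\nabla^\perp G=(\partial_yG,-\partial_xG)$. Set
$$v_1=-e^{-x}\nabla^\perp(e^xv''),\qquad v_2=e^{-y}\nabla^\perp(e^yv'),\qquad v_0=v-v_1-v_2.$$
Then $\operatorname{div}v_1=\partial_yv''$ and $\operatorname{div}v_2=\partial_xv'$, so $\operatorname{div}v_0=0$. In view of the Jacobians of the $T_i$, we get $(T_i)_*v_i=\nabla^\perp G_i$ for $i=0,1,2$, where $G_i=\mathcal O(\delta^a)$ is supported in a fixed compact subset of $T_i(O)$.

Use a finite partition of unity by small squares, and on each square a Fourier series multiplied by a product cutoff. Splitting each Fourier coefficient evenly between the two factors, we get
$$G_i(x,y)=\delta^a\sum_{n\ge1}\psi_n(x)\chi_n(y),\qquad\|\psi_n\|_{C^s}+\|\chi_n\|_{C^s}\le C_{s,q}\,n^{-q}\quad\text{for all }s,q.$$
The sets $\operatorname{supp}\psi_n\times\operatorname{supp}\chi_n$ lie in a fixed compact subset of $T_i(O)$. The Lie bracket of $\psi(x)\partial_y$ and $\chi(y)\partial_x$ is $\nabla^\perp(\psi\chi)$. So, with the appropriate sign,
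$$[\pm\delta^{a/2}\psi_n,\delta^{a/2}\chi_n]=\id+\delta^a\nabla^\perp(\psi_n\chi_n)+n^{-2}\mathcal O(\delta^{3a/2}).$$
Conjugate these maps by $T_i$, and compose them over $i=0,1,2$ and $n\le1/(3\delta)$. The omitted tails are smaller than any power of $\delta$. So the claim follows from \eqref{product}.

We may apply the claim again to $EW^{-1}$, and so on. After finitely many steps we see that, for any $q$, a family $E=\id+\mathcal O(\delta)$ as above is within $\mathcal O(\delta^q)$ of a product of at most $C_q/\delta$ blocks.

Now take an isotopy $D_t$ from the identity to $D$, supported in $rQ$, and let $1/\delta$ be an integer. The maps $D_{n\delta}D_{(n-1)\delta}^{-1}$, $1\le n\le1/\delta$, are $\id+\mathcal O(\delta)$ uniformly in $n$. Approximate them as above by products $W_n$, and put $W=W_{1/\delta}\cdots W_1$. Then $D^{-1}W$ is the composition of the maps $D_{n\delta}^{-1}W_nD_{(n-1)\delta}=\id+\mathcal O(\delta^q)$. By \eqref{product} it is $\id+\mathcal O(\delta^{q-1})$, and hence so is $DW^{-1}$. We have used at most $C_q\delta^{-2}$ blocks. To finish, take $q=2k^2+2$ and $1/\delta=\lfloor(\ell/C_q)^{1/2}\rfloor$.
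\end{proof}

\subsection{Contracting words.}

Fix three increasing diffeomorphisms $z,b,l$ of $\R$, with $z$ supported in $(-\frac12,\frac12)$ and $b,l$ supported in $(-\frac14,\frac14)$, such that
$$z(s)=2s\ \text{ and }\ l(s)=\log(1+s)\ \text{ for }|s|\le\tfrac18,\qquad b(s)=s/2\ \text{ for }|s|\le\tfrac15.$$
For $u\in\{z,b,l\}$ choose a diffeomorphism supported in $\inte Q$ which equals $(x,y)\mapsto(x,x+u(y-x))$ on the strip $|x|\le\frac1{10}$. Let $\hat u$ be its conjugate by the homothety of ratio $r$, so that $\hat u$ is supported in $\inte(rQ)$.

Let $\cD$ be the \emph{finite} set formed by the maps $\hat u^{\pm1}$, their conjugates by $(x,y)\mapsto(y,x)$, and the maps $\Gamma^v_{1/2}$ and $\Gamma_1^v(\Gamma^v_{1/2})^{-1}$ of Proposition \ref{model}.

For $j\ge2$ put $n=\lfloor j/2\rfloor$, and define the integer $q>0$ by $2^{-q}=\rho^{j-n}/r$. If $\sigma$ is the vertical type with exponent $e$, set
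$$w(j,\sigma)=\hat b^{\,j^2}\circ\hat l^{\,e}\circ\hat z^{\,q}.$$
For the horizontal types exchange the coordinates. These are words of length $O(j^2)$ in $\cD$.

Fix a smooth $\chi_0$ supported in $(-\frac14,\frac14)$ and equal to $1$ on $[-\frac15,\frac15]$. Define $\xi_e\partial_s$ as the pullback of $2^{-j^2}\chi_0\partial_s$ by $b^{j^2}\circ l^e$. Then \eqref{xi} holds. The moves defined with these functions will be called \emph{moves of level $j$}.

\begin{lema}\label{gain}
Let $\iota(p)=\rho^{j-n}p+(c,c)$ with $\iota(Q)\subset r^2Q$, and let $\iota'(p)=\rho^np+(c',c')$. Put $F=\iota'\circ w(j,\sigma)\circ\iota$. If $Z$ is the vector field of a move of level $j$, type $\sigma$ and profile $\psi$, then
$$\|F_*Z\|_{C^k}\le C_k\,2^{-j^2}\rho^{-kj}\,\|\psi\|_{C^k}.$$
\end{lema}

\begin{proof}
Suppose that $\sigma$ is vertical, and write $F(x,y)=\iota'(rX,rY)$. On the parallelogram $|x|\le10r$, $|y-x|\le\frac14$, which contains the support of $Z$, we have
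$$X=2^{-q}x+c/r,\qquad Y-X=b^{j^2}l^ez^q\big(2^{-q}(y-x)\big)=b^{j^2}l^e(y-x).$$
So in the coordinates $(X,Y)$ the field is $2^{-j^2}\psi(x)\chi_0(Y-X)\partial_Y$. Both $x$ and $Y-X$ are affine functions of the point $F(x,y)$, with derivatives $O(\rho^{-j})$.
\end{proof}

\subsection{Proof of Proposition \ref{smooth}.}

We call the indices $1,\dots,21$ \emph{letters}. For each $n\ge1$, list the eight words $w(j,\sigma)$ with $j\in\{2n,2n+1\}$ as $w_{n,2},w_{n,4},\dots,w_{n,16}$. Set $w_{n,18}=w_{n,20}=\id$, and call the letters $18$ and $20$ \emph{neutral}. We will construct the $\Psi_n$ so that, in every box,
\begin{equation}\label{plateau}
\Psi_n(p,t)=(w_{n,a}(p),t)\qquad\text{for }t\in I_a,\ a\text{ even}.
\end{equation}
Take $X_1$ tangent to $g\cL$, with $t$-component $1$ in the boxes. Suppose that $\Psi_1,\dots,\Psi_{j-1}$ and $X_j$ have been constructed, satisfying \eqref{plateau} and item (1).

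\emph{Places where $\Phi_j$ is explicit.} Define intervals by $I(a_1)=I_{a_1}$ and
$$I(a_j\dots a_1)=\alpha_{a_j}^{-1}\big(I(a_{j-1}\dots a_1)\big)\subset I_{a_j}.$$
For fixed $j$ they are disjoint and ordered lexicographically. Recall that $\Phi_j=g\Psi_1g\cdots\Psi_{j-1}g$. If $a_1,\dots,a_{j-1}$ are even, then \eqref{plateau} and Proposition \ref{model}(3) show that on $Q\times I(a_j\dots a_1)$, in any box,
\begin{equation}\label{chart}
\Phi_j(p,t)=(F(p),\alpha(t))\in r^2Q\times J,
\end{equation}
where $\alpha$ is affine and onto $J$. In particular $X_j=\partial_t$ on the image. We use two cases.
\begin{itemize}
\item The interval is \emph{plain} if $a_1,\dots,a_{j-1}$ are neutral. Then $F$ is a homothety of ratio $\rho^j$.
\item Let $j\ge2$ and $n=\lfloor j/2\rfloor$. The interval is a \emph{gate of type $\sigma$} if $a_n$ is the letter assigned to $w(j,\sigma)$ and the other letters among $a_1,\dots,a_{j-1}$ are neutral. Then $F$ is as in Lemma \ref{gain}.
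\end{itemize}
There are at least $2^j$ plain intervals, and the image of each takes time $\frac13$. This proves item (2).

Fix $a_j$. Each of the $2^{j-n-1}$ neutral choices of $a_{j-1},\dots,a_{n+1}$ can be completed to a plain interval, and also to a gate of any type. So inside $I_{a_j}$ we can find up to $2^{j-n-1}$ successive intervals, each of which is plain or a gate of a given type, as we please.

\emph{The inductive step.} Fix a box and drop the index $v$. We will choose an isotopy $\Theta_t$, supported in $\inte Q$, such that
$$\Theta_t=\id\ \text{ before }I_1,\qquad\Theta_t=w_{j,a}\Gamma_{1/2}\ \text{ on }I_a\ (a\text{ even}),\qquad\Theta_t=\Gamma_1\ \text{ after }I_{21}.$$
It will be locally constant outside some plain intervals and gates contained in the odd $I_a$. Define
$$\Psi_j(p,t)=(\Theta_t\Gamma_t^{-1}(p),t).$$
This map is supported in the interior of the box and satisfies \eqref{plateau}. The leaves of $\Psi_jg\cL$ are the curves $t\mapsto(\Theta_t(p),t)$. Thus $\Phi_{j+1}\cL=\Phi_j(\Psi_jg\cL)$ differs from $\Phi_j\cL$ only in the disjoint sets $\Phi_j(Q\times I)$, where $I$ runs over the intervals used.

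Fix a smooth $\eta:J\to[0,1]$, equal to $0$ near $\frac13$ and to $1$ near $\frac23$. To \emph{insert} an isotopy $(E_s)_{0\le s\le1}$, with $E_0=\id$, in an interval $I=[t_0,t_1]$ means to set $\Theta_t=E_{\eta(\alpha(t))}\Theta_{t_0}$ on $I$. If $Z_s$ is the velocity field of $E_s$, then by \eqref{chart} the new foliation is tangent on $\Phi_j(Q\times I)$ to
\begin{equation}\label{new}
X_{j+1}=\partial_t+\eta'(t)\,F_*Z_{\eta(t)}.
\end{equation}
Elsewhere put $X_{j+1}=X_j$. Item (1) is preserved.

Across each odd interval $I_a$, the map $\Theta_t$ has to be multiplied on the left by one of
$$w_{j,2}\Gamma_{1/2},\qquad w_{j,a+1}w_{j,a-1}^{-1},\qquad\Gamma_1\Gamma_{1/2}^{-1}.$$
Each is a word of length at most $Cj^2$ in $\cD$. For the first finitely many $j$ we simply insert, in one plain interval of $I_a$, any isotopy from the identity to this word.

For large $j$ we proceed as follows. Fix $k\ge2$ with $2^{k/4}\ge2/\rho$, and put $\ell=\lfloor2^{j/4}\rfloor$. By Lemma \ref{approx}, each $D\in\cD$ can be written as $D=EW$, where $\|E-\id\|_{C^k}\le\ell^{-k^2}$ and $W$ is a product of at most $6\ell$ moves. Since blocks do not depend on $\xi_0,\xi_1$, we may take these moves to be of level $j$. Our word becomes a product of at most $Cj^2(6\ell+1)$ factors, which is less than $2^{j-n-1}$ for large $j$.

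Insert these factors in successive intervals of $I_a$. A move is inserted, through its flow, in a gate of its type. A remainder $E$ is inserted, through $E_s=\id+s(E-\id)$, in a plain interval. The product is exactly the required word. By \eqref{new} and Lemma \ref{gain},
$$\|X_{j+1}-X_j\|_{C^k}\le C'_k\,\rho^{-kj}\big(2^{-j^2}+\ell^{-k^2}\big).$$
Hence there is $j_k$ such that, for all $j\ge j_k$, this procedure is possible and gives $\|X_{j+1}-X_j\|_{C^k}\le2^{-j}$. The number $j_k$ does not depend on the choices made at earlier steps, since only \eqref{plateau} and item (1) were used. Take the $j_k$ increasing, and use the value $k$ for $j_k\le j<j_{k+1}$. Then $X_j$ converges in every $C^k$ norm. This proves Proposition \ref{smooth} and completes the proof of the Main Theorem. \qed

\section{A minimal example whose fibers are pseudo-arcs.}\label{secmin}

We prove Theorem \ref{pseudo} by the Anosov--Katok method (\cite{AK}). Crooked trigonometric polynomials were used in this setting by B\'eguin, Crovisier and J\"ager (\cite{BCJ}), to obtain pseudo-circles as the fibers over a circle rotation. Continuous decompositions of the plane into pseudo-arcs, without dynamics, are due to Lewis and Walsh (\cite{LW}).

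By Bing's theorem (\cite{B}), a nondegenerate continuum is a pseudo-arc if it has the following two properties. It admits maps onto an arc with arbitrarily small fibers. Of any two intersecting subcontinua, one contains the other.

Call a real function $\psi$ \emph{$\ep$-crooked} if, for any two intersecting compact intervals $I,I'$ in its domain, one of $\psi(I),\psi(I')$ lies in the $\ep$-neighborhood of the other. Classically (see \cite[Section 2]{BCJ}) there is a continuous surjection $\psi:[-1,1]\to[-1,1]$ such that for all $a<b$ there are $a<c<d<b$ with $|\psi(c)-\psi(b)|<\ep$ and $|\psi(d)-\psi(a)|<\ep$. Such a map is $\ep$-crooked. Indeed, suppose $\psi(a)$ is $\ep$-far from $\psi(I')$ and $\psi(b)$ is $\ep$-far from $\psi(I)$, with $a\in I$, $b\in I'$ and, say, $a<b$. Then $c\notin I$, so $d\in[c,b]\subset I'$, which is absurd. Approximating by a polynomial, renormalizing, and composing with $\cos2\pi t$, we obtain for every $\ep$ an $\ep$-crooked trigonometric polynomial with range $[-1,1]$.

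\begin{proof}[Proof of Theorem \ref{pseudo}]
Start with $H_0=f_0=\id$, $r_1=\frac1{10}$ and $a_1=0$. Suppose that $H_{n-1}$, $r_n$ and $a_n\in\Q^2$ are given. Choose $r_{n+1}\le r_n/10$ so that
\begin{equation}\label{modulus}
d(p,q)\le5r_{n+1}\ \Longrightarrow\ d(H_{n-1}(p),H_{n-1}(q))\le1/n.
\end{equation}
Take an $r_{n+1}$-crooked trigonometric polynomial $\psi_n$ with range $[-1,1]$, and an integer $k_n\ge1/r_{n+1}$ with $k_na_n\in\Z^2$. Set
$$G_n(x,y)=\begin{cases}(x+r_n\psi_n(k_ny),\,y)&n\text{ odd},\\(x,\,y+r_n\psi_n(k_nx))&n\text{ even},\end{cases}$$
and put $H_n=H_{n-1}G_n$ and $f_n=H_nR_{a_{n+1}}H_n^{-1}$, where $R_a$ is the translation by $a$.

The map $G_n$ commutes with $R_{a_n}$, and all the lifts involved are entire. So $f_n^{\pm1}\to f_{n-1}^{\pm1}$ uniformly on $\{|\operatorname{Im}|\le1\}\subset\mathbb C^2$ as $a_{n+1}\to a_n$. Choose the rational vector $a_{n+1}$ very close to $a_n$, and such that all orbits of the periodic map $f_n$ are $\frac1n$-dense. If the successive choices are close enough, then $a_n\to a$, and $f_n$ converges to an analytic, area preserving diffeomorphism $f$ whose orbits are $\frac2n$-dense for every $n$. So $f$ is minimal. Since $d(H_n^{-1},H_{n-1}^{-1})\le r_n$, the maps $H_n^{-1}$ converge uniformly to a map $h$ homotopic to the identity, with $hf=R_ah$. As a factor of $f$, the translation $R_a$ is minimal, hence ergodic.

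Fix $z\in\T^2$. Let $\Delta_n=\cN_{2r_n}(z)$, and let $L_n$ be the segment of center $z$ and radius $r_n$ in the direction in which $G_n$ moves points. We have $G_n(\Delta_{n+1})\subset\Delta_n$ and $d(h,H_{n-1}^{-1})\le2r_n$. Therefore
$$h^{-1}(z)=\bigcap_nH_{n-1}(\Delta_n)$$
is a nested intersection of discs, and so a continuum. Put $K_n=H_{n-1}^{-1}(h^{-1}(z))\subset\Delta_n$. We claim that, in the Hausdorff distance,
\begin{equation}\label{haus}
d_H(K_n,L_n)\le2r_{n+1}.
\end{equation}
The inclusion $K_n\subset G_n(\Delta_{n+1})\subset\cN_{2r_{n+1}}(L_n)$ is clear. For the other one, let $K\subset\Delta_{n+1}$ be a continuum with $d_H(K,L_{n+1})\le2r_{n+2}$. Its projection to the direction of $L_{n+1}$ has length at least $r_{n+1}\ge1/k_n$. So all displacements in $[-r_n,r_n]$ occur when $G_n$ acts on $K$, and $d_H(G_n(K),L_n)\le2r_{n+1}$. By downward induction, $d_H(G_n\cdots G_{j-1}(L_j),L_n)\le2r_{n+1}$ for all $j>n$. As $j\to\infty$ these sets accumulate only on $K_n$, and \eqref{haus} follows.

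By \eqref{haus} with $n=1$, the fiber is not a point. By \eqref{modulus} and \eqref{haus}, it is within $1/n$ of $H_{n-1}(L_n)$, which depends continuously on $z$. So $z\mapsto h^{-1}(z)$ is continuous, that is, $h$ is open. The coordinate along $L_n$ maps $K_n$ onto an arc, with fibers of diameter at most $4r_{n+1}$. By \eqref{modulus}, this gives a map from $h^{-1}(z)$ onto an arc with fibers of diameter at most $1/n$.

Finally, let $C$ and $C'$ be intersecting subcontinua of $h^{-1}(z)$. The sets $H_n^{-1}(C)$ and $H_n^{-1}(C')$ lie in $\Delta_{n+1}$, and their projections to the direction of $L_{n+1}$ are intersecting intervals. Since $\psi_n$ is $r_{n+1}$-crooked, one of their images under $G_n$ lies in the $5r_{n+1}$-neighborhood of the other. By \eqref{modulus}, one of $C,C'$ lies in the $\frac1n$-neighborhood of the other. This holds for every $n$, so $C\subset C'$ or $C'\subset C$. Hence $h^{-1}(z)$ is a pseudo-arc.
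\end{proof}

\begin{obs}
The proof of Theorem \ref{pseudo} gives no Diophantine control on the translation, and the proof of the Main Theorem uses cutoff functions. We do not know whether the examples of the Main Theorem can be analytic, whether they can have infinitely many minimal sets, or whether they exist over every ergodic translation.
\end{obs}

\end{document}
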